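\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Main Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title{Scattering of large radial solutions of the Gross-Pitaevskii equation in energy critical and supercritical dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the long time behavior of radial solutions of the Gross-Pitaevskii equation with nonzero condition at infinity in all dimensions $n\geq4$. First, in the energy critical case $n=4$, every radial solution of finite energy scatters to a solution of the linearized equation, and so do all nearby nonradial solutions. Second, in the supercritical case $n\geq5$, every radial weak solution with bounded energy scatters. No smallness, regularity, uniqueness or energy inequality is assumed. The convergence is in the energy norm outside any ball, and on the whole space after averaging over unit time intervals. The average can be dropped if the energy is nonincreasing. The main step is a Liouville theorem. It follows from a monotonicity formula, obtained by weighting a higher conserved density of the one-dimensional equation with $|x|^{n-1}$.
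\end{abstract}

\section{Introduction}

This paper concerns the Gross-Pitaevskii (GP) equation
\begin{equation}\label{gp}
i\partial_tu+\Delta u+(1-|u|^2)u=0,\qquad (t,x)\in\R\times\R^n,
\end{equation}
with $u\to1$ at infinity. Its Hamiltonian is
\[
E(u)=\int_{\R^n}\frac12|\nabla u|^2+\frac14(1-|u|^2)^2\,dx .
\]
Let $X_1$ be the space of $w=w_1+iw_2$ with $w_1\in H^1$ and $w_2\in\dot H^1$. For $n\geq4$ the energy space is $X_0=1+(X_1\cap L^4)$, which equals $1+X_1$ when $n=4$. The linearization of \eqref{gp} at $u=1$ is
\begin{equation}\label{lin}
\partial_tw_1=-\Delta w_2,\qquad \partial_tw_2=(\Delta-2)w_1 .
\end{equation}
It conserves $E_0(w)=\int\frac12|\nabla w|^2+w_1^2\,dx$, and its solutions are dispersive sound waves.

Although (GP) is defocusing, its solutions need not disperse. Traveling waves were predicted at all speeds in $(0,\sqrt2)$ by Jones, Putterman and Roberts \cite{JPR}. They were constructed at small speeds in \cite{BS}, at all these speeds by Mari\c{s} \cite{Ma} for $n\geq3$, and recently in \cite{GLQW} for $n=2$. Lin, Wang and Zeng \cite{LWZ} proved a sharp stability criterion for such waves under a non-degeneracy condition, and built stable and unstable manifolds. Their results also cover $n\geq4$ and describe the flow near a traveling wave. Near the constant state, Gustafson, Nakanishi and Tsai proved scattering of small solutions for $n\geq4$ \cite{GNT06}, and of small localized solutions for $n=3$ \cite{GNT09}. The global question behind these works is whether traveling waves are the only obstruction to dispersion. Radial symmetry excludes traveling waves. For this reason Guo, Hani and Nakanishi \cite{GHN}, who proved small energy radial scattering for $n=3$, conjectured that smallness is unnecessary for radial data.

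We prove the corresponding statement in every dimension $n\geq4$. There are two difficulties. The usual Morawetz identities have no sign on a nonzero background, so they do not exclude large localized oscillating solutions. In addition, the equation is energy critical for $n=4$ and supercritical for $n\geq5$. For $n=4$, global well-posedness in $X_0$ was deduced in \cite{KOPV} from \cite{RV}, and the large time behavior was left open. For $n\geq5$, only weak solutions are known to exist globally for general data. The defocusing cubic equation with zero condition at infinity even has smooth radial solutions which blow up when $n=8,9$ \cite{MRRS}. Scattering theorems for that equation in the supercritical range, such as \cite{KV}, assume a bound on a critical norm.

By a \emph{weak solution} on an interval $I$ we mean a distributional solution of \eqref{gp} with $u-1\in L^\infty(I;X_1\cap L^4)$. We always take the representative which is weakly continuous in $t$. Every radial $u_0\in X_0$ is the initial value of a global radial weak solution (see the Appendix).

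\begin{mainthm}\label{mt1}
Let $n\geq4$ and let $u$ be a radial weak solution of \eqref{gp} on $[0,\infty)$. Then there is a unique solution $w\in C(\R;X_1)$ of \eqref{lin} such that
\[
e_\delta(t)=\|\nabla(u-w)\|_{L^2(|x|>\delta)}+\|\operatorname{Re}(u-1-w)\|_{L^2(|x|>\delta)}+\|u-1\|_{L^4(|x|>\delta)}
\]
has the following properties as $t\to\infty$.
\begin{itemize}
\item[(i)] $e_\delta(t)\to0$ for every $\delta>0$.
\item[(ii)] $\int_t^{t+1}e_0(s)^2ds\to0$, and $E_0(w)=\liminf E(u(t))$.
\item[(iii)] If $E(u(t))$ has a limit, in particular if it is conserved or nonincreasing, then $e_0(t)\to0$.
\end{itemize}
\end{mainthm}

We say that $u$ \emph{scatters} as $t\to\pm\infty$ if $\|u(t)-1-w^\pm(t)\|_{X_1}\to0$ for some solution $w^\pm$ of \eqref{lin}.

\begin{mainthm}\label{mt2}
Let $n=4$. The initial data whose solutions scatter in both time directions form an open subset of the full energy space $X_0=1+X_1$. This subset contains every radial element of $X_0$.
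\end{mainthm}

\begin{remark}
For $n\geq5$, Main Theorem \ref{mt1} applies to every weak continuation of a solution past a possible blow-up. In all dimensions $n\geq4$ it shows that there are no nonconstant radial time periodic solutions of bounded energy. The symmetry assumption cannot be removed, because of the traveling waves of \cite{Ma}. We do not treat $n\leq3$, and we make no claim of smoothness or uniqueness for $n\geq5$.
\end{remark}

The proof follows the scheme of Martel and Merle \cite{MM}, which was used for the one-dimensional (GP) in \cite{BGS,KM}. One first shows that weak limits of $u(t_k+\cdot)$, $t_k\to\infty$, are localized and regular, and then classifies such solutions.

For the first step we use the normal form of \cite{GNT07,GNT09} and a splitting into incoming and outgoing waves. Such splittings go back to Enss \cite{En}, and were used for radial nonlinear Schr\"odinger equations in \cite{Tao,KTV}. Here the nonlinearity may be very singular at the origin. We use only that it is integrable there and grows at most like a power of $1/|x|$. This gives $H^2$ regularity of the limits away from the origin, and the decay rate of a dipole at infinity.

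The second step is the main new point. Put $r=|x|$, $\eta=1-|u|^2$ and
\[
\mathcal P=-\operatorname{Re}(u_t\bar u_r)-\tfrac12\eta\operatorname{Im}(\bar uu_r).
\]
For $n=1$ this is one of the conserved densities of Zakharov and Shabat \cite{ZS}. For $n\geq2$ it is not conserved. However, for the weight $r^{n-1}$ all the curvature terms cancel, and formally
\begin{equation}\label{formal}
\frac d{dt}\int r^{n-1}\mathcal P\,dx=(n-1)\int r^{n-2}\Big(2|\Delta u|^2+3\eta\operatorname{Re}(\bar u\Delta u)+\tfrac12\eta^2(1+2|u|^2)\Big)dx .
\end{equation}
Where $|u|\leq1$ the integrand is a positive definite quadratic form in $(\Delta u,\eta)$. The region $|u|>1$ is handled by the sharp Hardy inequality. The weight also vanishes at the origin fast enough for the errors there to be controlled by the energy alone. This is why supercriticality does no harm. (See \cite{AC} for nonexistence results for breathers based on the classical virial functionals.) Finally, concentration at the origin is removed by a local virial estimate of the type of \cite{LS}.

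Section 2 separates the radiation from the solution and estimates the limit solutions. Section 3 contains the Liouville theorem. The two Main Theorems are proved in Section 4, and Section 5 lists some remaining problems. Weak solutions are constructed in the Appendix.

We fix some notation. Throughout, $n\geq4$, $2^*=\frac{2n}{n-2}$, and $\dot H^1\subset L^{2^*}$. We write $\la a,b\ra=\operatorname{Re}(a\bar b)$, $\la x\ra=(1+|x|^2)^{1/2}$ and
\[
u=1+v,\quad v=v_1+iv_2,\quad \rho=|u|^2,\quad \eta=1-\rho=-2v_1-|v|^2,\quad j=\la iu,\nabla u\ra .
\]
The radial component of $j$ is also denoted by $j$. The $L^p(\R^n)$ norm is $\|\cdot\|_p$, and the $L^2(r>R)$ norm is $\|\cdot\|_{>R}$. The letters $\lambda,\ell$ run over $2^{\mathbf Z}$. Constants in $\lesssim$ depend only on $n$ and on an upper bound $E_*$ for the energy. We set
\[
A=2-\Delta,\qquad H=|\nabla|A^{1/2}=\omega(|\nabla|),\qquad \omega(k)=k\sqrt{2+k^2}.
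\]
A \emph{Mikhlin symbol} is a function $\fa$ with $|\partial^\gamma\fa(\xi)|\leq C_\gamma|\xi|^{-|\gamma|}$ for all $\gamma$. We use the same letter for the Fourier multiplier, and allow constants to depend on the $C_\gamma$.

\section{Radiation and limit solutions}

\subsection{Weak solutions and the normal form}

We have the pointwise bounds
\begin{equation}\label{L4}
|v|^4\lesssim|v|^{2^*}+\eta^2\mathbf 1_{\{|v|>3\}},\qquad |v_1|\lesssim W:=|\eta|+|v|^2 .
\end{equation}
So the energy controls $\|v\|_{X_1}+\|v\|_4+\|W\|_2$. For radial $u$, the radial Sobolev inequality \cite{St} gives $|v|\lesssim r^{1-n/2}$. Thus $u$ is bounded on $\{r>1\}$, and $\eta$ is bounded in $H^1(r>1)$. Hence $|\eta|\lesssim r^{(1-n)/2}$ there. Altogether,
\begin{equation}\label{W}
|v|\lesssim r^{1-n/2},\qquad W\lesssim r^{2-n}+r^{-3/2}.
\end{equation}

A radial weak solution satisfies, in the sense of distributions,
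\begin{align}
\partial_t\eta&=2\dv j&&\text{in }I\times\R^n,\label{mass}\\
\partial_tj&=-2\dv\operatorname{Re}(\nabla u\otimes\nabla\bar u)-\tfrac12\nabla\Delta\eta+\rho\nabla\eta&&\text{in }I\times\{r>0\}.\label{mom}
\end{align}
Both follow by mollifying \eqref{gp} in $x$. For \eqref{mass}, the error $\la u^\varepsilon,i(\eta u)^\varepsilon\ra$ tends to $0$ in $L^1_{loc}$, since $u\in L^4_{loc}$ and $\eta u\in L^{4/3}_{loc}$. For \eqref{mom}, we use that $\eta u$ is bounded in $H^1_{loc}(r>0)$.

\begin{lemma}\label{comp}
Let $u_k$ be radial weak solutions with energy at most $E_*$, defined on intervals exhausting $\R$. A subsequence converges to a radial weak solution $u$ on $\R$, with energy at most $E_*$, in the following sense. For every $t$, we have $v_k(t)\rightharpoonup v(t)$ in $X_1\cap L^4$ and $\eta_k(t)\rightharpoonup\eta(t)$ in $L^2$. Moreover $v_k(t)\to v(t)$ in $L^3_{loc}$ and locally uniformly in $\{r>0\}$.
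\end{lemma}

\begin{proof}
The derivatives $\partial_tv_k$ are bounded in $H^{-1}+L^{4/3}$. By the theorems of Rellich and Arzel\`a-Ascoli, a subsequence converges in $C_{loc}(\R;L^2_{loc})$. By the $L^4$ bound it converges in $C_{loc}(\R;L^3_{loc})$, so we can pass to the limit in \eqref{gp}. The other statements follow from the energy bound and radial symmetry.
\end{proof}

If $u$ is a radial weak solution on $[0,\infty)$ and $t_k\to\infty$, we call any such limit of $u(t_k+\cdot)$ a \emph{limit solution} of $u$.

For $y=y_1+iy_2\in L^2$ define
\[
Ly=A^{-1/2}y_1+i|\nabla|^{-1}y_2,\qquad \Lambda y=(\nabla Ly,\,-2\operatorname{Re}Ly).
\]
Then $L:L^2\to X_1$ is an isomorphism with $2E_0(Ly)=\|y\|_2^2$, and the solutions of \eqref{lin} in $X_1$ are the functions $Le^{-itH}f$, $f\in L^2$. The components of $\Lambda y$ are real linear combinations of real and imaginary parts of terms $\fa y$, with Mikhlin symbols $\fa$. To a solution $u$ we associate
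\[
y=A^{-1/2}(-\Delta v_1-\eta)+i|\nabla|v_2 ,
\]
which is bounded in $L^2$. Up to the factor $A^{1/2}$, this is the variable of \cite{GNT07,GNT09}. Since $-\Delta v_1-\eta=Av_1+|v|^2$, we have
\begin{equation}\label{Q}
v=Ly-A^{-1}|v|^2,\qquad(\nabla v,\eta)=\Lambda y+Q,\qquad Q=\big(-A^{-1}\nabla|v|^2,\ A^{-1}\Delta|v|^2\big).
\end{equation}

\begin{lemma}\label{nf}
Let $u$ be a radial weak solution, and put
\[
B=4v_1\nabla v_2+\nabla(|v|^2v_2),\qquad\Gamma=\eta v_1,\qquad\N=(B,\Gamma,\nabla\Gamma).
\]
(i) After any smooth frequency localization to an annulus,
\begin{equation}\label{eqy}
\partial_ty+iHy=\fm\N:=-A^{-1/2}\dv B+i|\nabla|(1-\Delta)^{-1}(\Gamma-\dv\nabla\Gamma).
\end{equation}
The symbol $\fm$ satisfies $|\partial^\gamma\fm|\lesssim_\gamma\min(1,|\xi|)|\xi|^{-|\gamma|}$, and
\begin{equation}\label{N}
|\N|\lesssim W(|\nabla v|+|\eta|),\qquad\|\N\|_1\lesssim1 .
\end{equation}
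(ii) $Q$ is bounded in $H^1(r>\delta)$ for each $\delta>0$, and for $R\geq1$,
\begin{equation}\label{Qest}
\|Q\|_{H^1(r>2R)}\lesssim R^{-1}\|\nabla v\|_{>R}+e^{-R}.
\end{equation}
\end{lemma}

\begin{proof}
(i) Equation \eqref{gp} reads
\[
\partial_tv_1=-\Delta v_2-\eta v_2,\qquad\partial_tv_2=\Delta v_1+\eta+\Gamma .
\]
By \eqref{mass} and $j=(1+v_1)\nabla v_2-v_2\nabla v_1$,
\[
\partial_t(-\Delta v_1-\eta)=\Delta^2v_2+\Delta(\eta v_2)-2\dv j=-A\Delta v_2-\dv B .
\]
This gives \eqref{eqy}. The bounds \eqref{N} follow from \eqref{L4} and $\|W\|_2\lesssim1$.

(ii) The function $g=\nabla|v|^2$ is bounded in $L^{4/3}$, and $|g|\lesssim r^{1-n/2}|\nabla v|$. The operators $\nabla^kA^{-1}$, $k\leq2$, are bounded on $L^2$. Their kernels are smooth away from the origin and are $O(e^{-\sqrt2|x|})$ at infinity. We use the $L^2$ bound for $g\mathbf 1_{r>R}$, and Young's inequality for $g\mathbf 1_{r\leq R}$. This works for every $R>0$, and gives \eqref{Qest} for $R\geq1$.
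\end{proof}

\subsection{Incoming and outgoing waves}

Choose a real $\psi\in C_0^\infty((\frac12,2))$ with $\sum_\lambda\psi(k/\lambda)^2=1$ for $k>0$. Let $P_\lambda=\psi(|\nabla|/\lambda)^2$ and $\tilde P_\lambda=P_{\lambda/2}+P_\lambda+P_{2\lambda}$.

\begin{lemma}\label{inout}
On radial $L^2$ functions there is a splitting $P_\lambda=P_\lambda^++P_\lambda^-$ into nonnegative operators, whose ranges have Fourier support in $\{\lambda/2\leq|\xi|\leq2\lambda\}$, with the following properties.

(i) The sums $P^\pm=\sum_\lambda P_\lambda^\pm$ converge strongly, $P^++P^-=\mathrm{Id}$, and $P^-e^{-itH}\to0$ strongly as $t\to+\infty$.

(ii) For integers $m\geq0$, Mikhlin symbols $\fa$, $t\geq0$ and $\ell\geq1/\lambda$,
\begin{equation}\label{prop}
\|\la x/\ell\ra^m\fa P_\lambda^\pm e^{\pm itH}f\|_2\lesssim_m\big\la\la\lambda\ra t/\ell\big\ra^{-2}\|\la x/\ell\ra^{m+2}\tilde P_\lambda f\|_2 .
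\end{equation}
If $\fa$ is replaced by $\nabla\fa$, the right side is multiplied by $\lambda$.
\end{lemma}

\begin{proof}
Let $c_\lambda=\lambda\la\lambda\ra$ and $\tau=\omega(k)/c_\lambda$. For radial $f$ define
\[
(J_\lambda f)(s)=C_n\int e^{is\tau}\psi(k/\lambda)\hat f(k)\,k^{\frac{n-1}2}\Big(\frac{dk}{d\tau}\Big)^{1/2}d\tau,\qquad s\in\R .
\]
By Plancherel's theorem, $J_\lambda^*J_\lambda=P_\lambda$ for a suitable constant $C_n$. Also
\[
(J_\lambda e^{-itH}f)(s)=(J_\lambda f)(s-c_\lambda t).
\]
Set $P_\lambda^\pm=J_\lambda^*\mathbf 1_{\pm s>0}J_\lambda$. Then $0\leq P^\pm_\lambda\leq P_\lambda$, so the sums converge and $0\leq P^\pm\leq\mathrm{Id}$. Hence
\[
\|P^-e^{-itH}f\|_2^2\leq\sum_\lambda\int_{s<-c_\lambda t}|J_\lambda f|^2ds\to0,
\]
which proves (i).

The maps $k/\lambda\mapsto\tau$ on $[\frac12,2]$ and their inverses have derivatives of all orders bounded uniformly in $\lambda$. Weights in $\lambda x$ correspond to derivatives in $\xi/\lambda$, and weights in $s$ to derivatives in $\tau$. By the Leibniz rule,
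\[
\|\la s\ra^mJ_\lambda f\|_2\lesssim\|\la\lambda x\ra^mf\|_2,\qquad\|\la\lambda x\ra^m\fa J_\lambda^*g\|_2\lesssim\|\la s\ra^mg\|_2
\]
for all $m\geq0$. Let $b=\lambda\ell\geq1$. Since $\la s/b\ra^m\sim1+b^{-m}\la s\ra^m$, the same bounds hold with the weights $\la s/b\ra$ and $\la x/\ell\ra$. For $\pm s>0$ and $t\geq0$,
\[
\la s/b\ra^m\leq\la c_\lambda t/b\ra^{-2}\la(s\pm c_\lambda t)/b\ra^{m+2}.
\]
As $c_\lambda/b=\la\lambda\ra/\ell$ and $J_\lambda=J_\lambda\tilde P_\lambda$, we obtain \eqref{prop}. Only the values of the symbol on $|\xi|\sim\lambda$ were used, so the last assertion follows by taking the symbol $\xi\fa/\lambda$.
\end{proof}

\subsection{The nonradiating part}

Let $u$ be a radial weak solution on $\R$ or on $[0,\infty)$. In the second case we extend $\N$ by zero to $t<0$. Define
\begin{equation}\label{K}
K_\lambda(t)=\int_{-\infty}^0P_\lambda^-e^{isH}\fm\N(t+s)\,ds-\int_0^\infty P_\lambda^+e^{isH}\fm\N(t+s)\,ds .
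\end{equation}
Let $\N_\ell=\N\mathbf 1_{\ell/2<r\leq\ell}$ and $\sigma(\ell)=\sup_t\|\N_\ell(t)\|_2$. By \eqref{W} and \eqref{N},
\begin{equation}\label{sigma}
\sigma(\ell)\lesssim\ell^{2-n}+\ell^{-3/2}.
\end{equation}
From now on we fix $m=2n$.

\begin{proposition}\label{propK}
The $L^2$ norms of the integrands in \eqref{K} are bounded by an integrable function of $s$ which depends only on $\lambda$ and $E_*$. Let $\fa$ be a Mikhlin symbol and $R>0$. The series $\fa K(t):=\sum_\lambda\fa K_\lambda(t)$ converges in $L^2(r>R)$ uniformly in $t$, and its values form a precompact subset of $L^2(r>R)$. Moreover, for all $t$,
\begin{align}
\|\fa K(t)\|_{>R}&\lesssim R^{-n/2}+\sum_\ell\la R/\ell\ra^{-m}\ell\,\sigma(\ell),\label{K1}\\
\Big(\int_t^{t+1}\|\nabla\fa K\|_{>R}^2\Big)^{1/2}&\lesssim R^{-n/2}+\sum_\ell\la R/\ell\ra^{-m}\ell\la\ell\ra\sigma(\ell).\label{K2}
\end{align}
\end{proposition}

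\begin{proof}
For each $\lambda$ we split $\N=\N\mathbf 1_{r\leq1/\lambda}+\sum_{\ell>1/\lambda}\N_\ell$, and accordingly
\[
K_\lambda=K_\lambda^0+\sum_{\ell>1/\lambda}K_{\lambda,\ell}.
\]
The operator $\fm$ maps each piece to a radial function.

\emph{The inner piece.} The kernel of $\tilde P_\lambda\fm$ is $O(\min(1,\lambda)\lambda^n\la\lambda x\ra^{-M})$ for every $M$. Since $\|\N\|_1\lesssim1$,
\[
\|\la\lambda x\ra^{m+2}\tilde P_\lambda\fm(\N\mathbf 1_{r\leq1/\lambda})\|_2\lesssim\min(1,\lambda)\lambda^{n/2}.
\]
We apply \eqref{prop} with $\ell=1/\lambda$ and integrate in $s$. This gives
\begin{equation}\label{inner}
\|\la\lambda x\ra^m\fa K_\lambda^0\|_2+\|\la\lambda x\ra^m\nabla\fa K_\lambda^0\|_2\lesssim\lambda^{n/2}.
\end{equation}
The contribution to \eqref{K1} and \eqref{K2} is at most $\sum_\lambda\lambda^{n/2}\la\lambda R\ra^{-m}\lesssim R^{-n/2}$.

\emph{The shells.} Let $b_{\lambda,\ell}(t)=\|\la x/\ell\ra^{m+2}\tilde P_\lambda\fm\N_\ell(t)\|_2$. The weight is a polynomial and $\lambda\ell\geq1$. So the Leibniz rule on the Fourier side gives
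\begin{equation}\label{b}
\sum_{\lambda>1/\ell}\min(1,\lambda)^{-2}\,b_{\lambda,\ell}(t)^2\lesssim\|\la x/\ell\ra^{m+2}\N_\ell(t)\|_2^2\lesssim\sigma(\ell)^2 .
\end{equation}
By \eqref{prop},
\begin{equation}\label{shell}
\|\la x/\ell\ra^m\fa K_{\lambda,\ell}(t)\|_2\lesssim\int\big\la\la\lambda\ra s/\ell\big\ra^{-2}b_{\lambda,\ell}(t+s)\,ds\lesssim\min(\lambda,\lambda^{-1})\,\ell\,\sigma(\ell).
\end{equation}
Summing in $\lambda$ and $\ell$ proves \eqref{K1}. By \eqref{sigma}, the right side of \eqref{K1} is finite and $\sum_{\ell>1/\lambda}\ell(\ell^{2-n}+\ell^{-3/2})<\infty$. This gives the uniform convergence and the integrable majorant. Each term $\fa K_\lambda^0(t)$ or $\fa K_{\lambda,\ell}(t)$ has compact Fourier support and is bounded in a weighted $L^2$ space. So it ranges over a precompact set, and then so does the sum.

For \eqref{K2}, we use \eqref{shell} for $\nabla\fa$, with the kernel $h_\lambda(s)=\lambda\la\la\lambda\ra s/\ell\ra^{-2}$. Uniformly in $\lambda$,
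\[
\|h_\lambda\|_{L^1(p,p+1)}\lesssim\ell\la\ell\ra\la p\ra^{-2},\qquad p\in\mathbf Z .
\]
Multiplication by the polynomial $\la x/\ell\ra^m$ preserves Fourier supports, so the weighted terms are almost orthogonal in $\lambda$. The inequalities of Young and Minkowski, and \eqref{b}, now yield
\begin{align*}
\Big\|\la x/\ell\ra^m\sum_{\lambda>1/\ell}\nabla\fa K_{\lambda,\ell}\Big\|_{L^2((t,t+1)\times\R^n)}
&\lesssim\ell\la\ell\ra\sum_p\la p\ra^{-2}\Big(\int_{t+p}^{t+p+2}\sum_\lambda b_{\lambda,\ell}^2\Big)^{1/2}\\
&\lesssim\ell\la\ell\ra\sigma(\ell).
\end{align*}
Summing in $\ell$ proves \eqref{K2}.
\end{proof}

\begin{lemma}\label{dec}
Let $u$ be a radial weak solution on $[0,\infty)$. There is a radial $y_+\in L^2$ such that $K=\sum_\lambda K_\lambda$ converges in $L^2$ and
\begin{equation}\label{decomp}
y(t)=P^+e^{-itH}y_++P^-e^{-itH}y(0)+K(t),\qquad t\geq0 .
\end{equation}
For every limit solution of $u$, the corresponding quantities satisfy $y(t)=K(t)$ for all $t\in\R$.
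\end{lemma}

\begin{proof}
Let $y_+$ be a weak limit of $e^{iT_kH}y(T_k)$ for some $T_k\to\infty$. Apply $P_\lambda^+$ to the Duhamel formula for \eqref{eqy} between $t$ and $T_k$, and let $k\to\infty$. Apply $P_\lambda^-$ to the Duhamel formula between $0$ and $t$. Adding the results,
\begin{equation}\label{decl}
P_\lambda y(t)=P_\lambda^+e^{-itH}y_++P_\lambda^-e^{-itH}y(0)+K_\lambda(t).
\end{equation}
Summing in $\lambda$ gives \eqref{decomp}.

Now replace $t$ by $t_k+t$ in \eqref{decl}, where $u(t_k+\cdot)$ converges as in Lemma \ref{comp}. The first two terms on the right tend weakly to $0$. At each time, $y$ converges weakly in $L^2$. Also $B$ and $\Gamma$ converge as distributions, and $\N$ is bounded in $L^1$, so $\tilde P_\lambda\fm\N$ converges weakly in $L^2$. By Proposition \ref{propK} we may use dominated convergence in \eqref{K}. Thus $P_\lambda y=K_\lambda$ for the limit solution.
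\end{proof}

\begin{proposition}\label{decay}
Every limit solution satisfies $\nabla^2u\in L^2_{loc}(\R\times\{r>0\})$. For all $R\geq1$ and $t\in\R$,
\begin{equation}\label{dipole}
\|\nabla u(t)\|_{>R}^2+\|\eta(t)\|_{>R}^2\lesssim R^{-n},\qquad\int_t^{t+1}\|\nabla^2u\|_{>R}^2\lesssim R^{1-n}.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{dec} and \eqref{Q}, $(\nabla v,\eta)=\Lambda K+Q$. Let
\[
d(R)=\sup_t\|(\nabla v,\eta)(t)\|_{>R}.
\]
Suppose that $d(R)\lesssim R^{-\beta}$ for $R\geq1$, with $0\leq\beta\leq n/2$. This is true for $\beta=0$. By \eqref{W} and \eqref{N}, $\sigma(\ell)\lesssim\ell^{-3/2-\beta}$ for $\ell\geq2$. The terms $\ell\leq1$ in \eqref{K1} are $O(R^{-m})$, by \eqref{sigma}. So \eqref{K1} and \eqref{Qest} give
\[
d(2R)\lesssim R^{-n/2}+R^{-\beta-1/2}.
\]
After $n$ steps we reach $\beta=n/2$, which is the first estimate. Then $\sigma(\ell)\lesssim\ell^{-(n+3)/2}$ for $\ell\geq2$. Hence the right side of \eqref{K2} is finite for each $R>0$, and is $O(R^{(1-n)/2})$ for $R\geq1$. Together with Lemma \ref{nf}(ii), this proves the remaining assertions.
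\end{proof}

\section{Rigidity of limit solutions}

In this section we prove the following Liouville theorem.

\begin{theorem}\label{liou}
Let $u$ be a radial weak solution on $\R$ with $\nabla^2u\in L^2_{loc}(\R\times\{r>0\})$ which satisfies \eqref{dipole}. Then $u\equiv1$.
\end{theorem}

\subsection{The monotonicity formula}

Let $u$ be as in Theorem \ref{liou}. Put
\[
D=\Delta u+\eta u=-iu_t,\qquad G=|u_r|^2,\qquad\mathcal P=-\la u_t,u_r\ra-\tfrac12\eta j,
\]
\[
Z=2|\Delta u|^2+3\eta\la u,\Delta u\ra+\tfrac12\eta^2(1+2\rho).
\]
All integrals are over $\R^n$ with respect to $dx$, unless $dr$ or a time variable is written.

\begin{lemma}\label{vir}
Let $a\in C_0^\infty((0,\infty))$ and $\kappa=(n-1)a/r-a'$. In the sense of distributions in $t$,
\begin{equation}\label{virial}
\frac d{dt}\int a\mathcal P=\int a'Z-\int\kappa'\la D,u_r\ra+\int\kappa\Big(\frac{\eta_r^2}8-\frac32j^2-\frac{\eta\Delta\eta}4+\frac{\eta^2(1+2\rho)}4\Big).
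\end{equation}
\end{lemma}

\begin{proof}
Let $X=a\,x/r$. We use the elementary identities
\[
\dv X=2a'+\kappa,\qquad[\Delta,a\partial_r]u=2a'\Delta u-\kappa'u_r,\qquad2\int ah\dv\Big(h\frac xr\Big)=\int\kappa h^2,
\]
the last for real radial $h$. We also use
\begin{equation}\label{uDu}
\la u,\Delta u\ra=-\tfrac12\Delta\eta-G,\qquad\int a\eta\rho\eta_r=-\int q\dv X,\qquad q=\frac{\eta^2}2-\frac{\eta^3}3 .
\end{equation}

First, suppose that $u$ and $f$ are smooth and radial, and $-iu_t=D=\Delta u+f$. Then $u_{tt}=-\Delta D+if_t$, and an integration by parts gives
\[
-\frac d{dt}\int a\la u_t,u_r\ra=\int\la D,[\Delta,a\partial_r]u\ra-a\la D,f_r\ra-a\la if_t,u_r\ra .
\]
By mollification in $(t,x)$ this holds for our solution with $f=\eta u$, since $D$, $\nabla^2u$, $f_t$, $\nabla f$ belong to $L^2_{loc}(\R\times\{r>0\})$. For this $f$,
\[
\la D,f_r\ra+\la if_t,u_r\ra=\eta_r\la D,u\ra+\eta_tj .
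\]
We have $\la D,u\ra=-\frac12\Delta\eta-G+\eta\rho$, and $\int a\eta_tj=\int\kappa j^2$ by \eqref{mass}. Therefore
\begin{equation}\label{v1}
-\frac d{dt}\int a\la u_t,u_r\ra=\int\la D,2a'\Delta u-\kappa'u_r\ra+\kappa\Big(\frac{\eta_r^2}4-j^2\Big)+a\eta_rG+q\dv X .
\end{equation}

Second, we test \eqref{mom} with $\varphi(t)\eta X$, $\varphi\in C_0^\infty(\R)$. This is allowed, because locally in $\R\times\{r>0\}$ we have $\eta\in H^1_{t,x}$ and $j,G,\Delta\eta\in L^2_{t,x}$. We get
\begin{align}
\frac d{dt}\int a\eta j&=\int\kappa j^2+2(a\eta)_rG+\tfrac12\dv(\eta X)\Delta\eta+a\eta\rho\eta_r\nonumber\\
&=\int\kappa\Big(j^2+\frac{\eta_r^2}4\Big)+2a'\eta G+2a\eta_rG+\Big(\frac{\eta\Delta\eta}2-q\Big)\dv X .\label{v2}
\end{align}

Subtract one half of \eqref{v2} from \eqref{v1}. The terms $a\eta_rG$ cancel. We substitute $\dv X=2a'+\kappa$ and $\frac32q=\frac14\eta^2(1+2\rho)$. The terms containing $\kappa$ and $\kappa'$ are then those of \eqref{virial}. The coefficient of $a'$ is
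\[
2\la D,\Delta u\ra-\eta G-\tfrac12\eta\Delta\eta+\tfrac12\eta^2(1+2\rho),
\]
which equals $Z$ by \eqref{uDu}.
\end{proof}

For $a=r^{n-1}$ we have $\kappa=0$, and \eqref{virial} becomes \eqref{formal}. The next lemma shows that its right side is coercive.

\begin{lemma}\label{coer}
For $0\leq\theta\in C_0^\infty((0,\infty))$ let
\[
\D_\theta=\int\theta r^{n-2}\big(|\Delta u|^2+\eta^2(1+\rho)\big).
\]
Then for a.e. $t$,
\[
\int\theta r^{n-2}Z\geq\frac1{10}\D_\theta-\frac34\int r^{n-2}\eta^2|\Delta\theta| .
\]
\end{lemma}

\begin{proof}
Where $\eta\geq0$, we have $\rho\leq1$ and
\[
3|\eta\la u,\Delta u\ra|\leq\tfrac74|\Delta u|^2+\tfrac97\eta^2\rho .
\]
So $Z\geq\frac14|\Delta u|^2+\frac3{14}\eta^2$ there. Let $\zeta=\min(\eta,0)$. By \eqref{uDu}, $\zeta\la u,\Delta u\ra\geq-\frac12\zeta\Delta\eta$. Hence at every point
\[
Z\geq\tfrac1{10}\big(|\Delta u|^2+\eta^2(1+\rho)\big)-\tfrac32\zeta\Delta\eta .
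\]
Put $h=r^{n-2}\zeta$, so that $r^{n-1}\zeta_r=rh_r-(n-2)h$. Since $\eta_r=\zeta_r$ on $\{\eta<0\}$,
\begin{align*}
-\int_0^\infty\theta r^{n-2}\zeta\,\Delta\eta\;r^{n-1}dr&=\int_0^\infty(\theta h)_r\big(rh_r-(n-2)h\big)dr\\
&=\int_0^\infty\Big(\theta h_r^2-\frac12h^2\Delta\theta\Big)r\,dr .
\end{align*}
We drop the term $\theta h_r^2$ and use $h^2r\leq r^{n-2}\eta^2r^{n-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{liou}}

For $0<\delta<1\leq R$, choose $\theta=\theta_{\delta,R}$ with the following properties. It equals $1$ on $[\delta,R]$, vanishes outside $(\delta/2,2R)$, and is monotone on the two remaining intervals. Moreover $|\theta^{(k)}|\lesssim_kr^{-k}$. Let $M_\theta=\int\theta r^{n-1}\mathcal P$.

\textbf{Step 1.} We claim that
\begin{equation}\label{ineq}
M_\theta'\geq\frac{n-1}{10}\D_\theta-C\,\mathcal E_{\delta,R},
\end{equation}
where $C$ is independent of $\delta,R$, and
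\[
\mathcal E_{\delta,R}=\int_{r<\delta}(G+\eta^2)+R^{n-2}\int_{r>R}(|\Delta u|^2+G+\eta^2).
\]
We apply Lemma \ref{vir} with $a=\theta r^{n-1}$. Then
\[
a'=(n-1)\theta r^{n-2}+\theta'r^{n-1},\qquad\kappa=-\theta'r^{n-1}.
\]
The main term is estimated by Lemma \ref{coer}. All other terms are supported in $S=\{\delta/2<r<\delta\}\cup\{R<r<2R\}$, where $|\kappa^{(k)}|\lesssim r^{n-2-k}$. We have
\[
\la D,u_r\ra=\tfrac12G_r+\tfrac{n-1}rG-\tfrac14(\eta^2)_r,\qquad\eta\Delta\eta=\tfrac12\Delta(\eta^2)-\eta_r^2,\qquad j^2+\tfrac14\eta_r^2=\rho G .
\]
After integration by parts, the last two integrals in \eqref{virial} and the error in Lemma \ref{coer} are bounded by a constant times
\begin{equation}\label{err}
\int_S\big(r^{n-4}+r^{n-2}(1+\rho)\big)(G+\eta^2).
\end{equation}
By \eqref{W}, $r^{n-2}(1+\rho)\lesssim1$ for $r<1$, and $\rho\lesssim1$ for $r>1$. Since $n\geq4$, \eqref{err} is $O(\mathcal E_{\delta,R})$.

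It remains to consider $\int\theta'r^{n-1}Z$. On the inner shell, $\theta'\geq0$ and $Z\geq-\frac18\eta^2\rho$ by completing the square. So this part is bounded below by a negative multiple of \eqref{err}. On the outer shell, $|Z|\lesssim|\Delta u|^2+\eta^2$. This proves \eqref{ineq}.

By \eqref{dipole}, the integrals of $\mathcal E_{\delta,R}$ over unit time intervals are uniformly bounded. By \eqref{dipole} and dominated convergence, $\mathcal E_{\delta,R}\to0$ in $L^1_{loc}(\R)$ as $\delta\to0$ and $R\to\infty$.

\textbf{Step 2.} We remove the cutoff. Note that $|\mathcal P|\lesssim(|\Delta u|+|\eta||u|)|u_r|$. So for $b\geq1$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{Mb}
\int\theta r^{n-1}|\mathcal P|\lesssim b^{n/2}\D_\theta^{1/2}+\mu_b,\qquad\mu_b=\int_{r>b}r^{n-1}|\mathcal P| .
\end{equation}
By \eqref{dipole} on dyadic shells,
\begin{equation}\label{mu}
\int_t^{t+1}\mu_b\,ds\lesssim\sum_{\ell\geq b}\ell^{n-1}\ell^{(1-n)/2}\ell^{-n/2}\lesssim b^{-1/2}.
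\end{equation}
Fix $\varphi\in C_0^\infty(\R)$ equal to $1$ on $[0,1]$. We test \eqref{ineq} with a translate of $\varphi^2$, and use \eqref{Mb} and \eqref{mu} with $b=1$. The result is
\[
\int\varphi(s-t)^2\D_\theta\,ds\lesssim\Big(\int\varphi(s-t)^2\D_\theta\,ds\Big)^{1/2}+1 .
\]
The left side is finite, so it is bounded uniformly in $t,\delta,R$. Define $\D$ and $M$ as $\D_\theta$ and $M_\theta$ with $\theta\equiv1$. By Fatou's lemma, $\sup_t\int_t^{t+1}\D\,ds<\infty$. By \eqref{Mb}, $r^{n-1}\mathcal P$ is integrable on $(t,t+1)\times\R^n$. Thus $M_\theta\to M$ and $\D_\theta\to\D$ in $L^1_{loc}(\R)$. We obtain, in the sense of distributions,
\begin{equation}\label{mono}
M'\geq\frac{n-1}{10}\D,
\end{equation}
together with
\begin{equation}\label{Mav}
\int_t^{t+1}|M|\,ds\lesssim b^{n/2}\Big(\int_t^{t+1}\D\,ds\Big)^{1/2}+b^{-1/2},\qquad b\geq1 .
\end{equation}

\textbf{Step 3.} By \eqref{mono}, $M$ agrees a.e. with a nondecreasing function. By \eqref{Mav} this function is bounded. Therefore $\D\in L^1(\R)$. Letting $t\to\pm\infty$ and then $b\to\infty$ in \eqref{Mav}, we find $M(\pm\infty)=0$. So $M=0$ and $\D=0$ a.e. This means $\eta=0$ and $\Delta u=0$ for $r>0$. By \eqref{uDu}, $G=0$. Hence $u\equiv1$, and Theorem \ref{liou} is proved.

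\section{Proof of scattering}

We shall use the following facts about a solution $w=Le^{-itH}f$ of \eqref{lin}. As $t\to\infty$,
\begin{equation}\label{free}
\|w(t)\|_{2^*}+\||\nabla|^{-1}e^{-itH}f\|_{2^*}\to0,\qquad\Lambda e^{-itH}f\to0\ \text{ in }L^2_{loc}.
\end{equation}
For $\hat f\in C_0^\infty(\R^n\setminus\{0\})$ they follow from stationary phase. The general case follows by density and the Sobolev inequality.

\subsection{Radial solutions}

We prove Main Theorem \ref{mt1}. Let $y_+$ be given by Lemma \ref{dec}, and put
\[
w=Le^{-itH}y_+,\qquad\Phi(t)=(\nabla v,\eta)(t)-\Lambda e^{-itH}y_+=\big(\nabla(u-w),\ \eta+2w_1\big).
\]

\textbf{Step 1. Convergence away from the origin.} By Proposition \ref{decay} and Theorem \ref{liou}, every limit solution of $u$ equals $1$. By Lemma \ref{comp}, $(\nabla v,\eta)(t)\rightharpoonup0$ in $L^2$ as $t\to\infty$. Hence $\Phi(t)\rightharpoonup0$. By \eqref{Q} and \eqref{decomp},
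\[
\Phi(t)=\Lambda K(t)+Q(t)+\Lambda P^-e^{-itH}(y(0)-y_+).
\]
The last term tends to $0$ in $L^2$, by Lemma \ref{inout}(i). The first two range over precompact subsets of $L^2(r>\delta)$, by Proposition \ref{propK} and Lemma \ref{nf}(ii). Therefore
\begin{equation}\label{ext}
\|\Phi(t)\|_{>\delta}\to0\qquad\text{for every }\delta>0 .
\end{equation}
By \eqref{free}, $(\nabla v,\eta)(t)\to0$ in $L^2(\delta<r<2)$ for every $\delta>0$. Since $\eta$ and $j$ are bounded in $L^{4/3}(r<2)$, it follows that
\begin{equation}\label{nu}
\nu(t):=\int_{r<2}(|j|+|\eta|)+\int_{1<r<2}(|\nabla u|^2+\eta^2)\to0 .
\end{equation}

\textbf{Step 2. No concentration at the origin.} Let $a=r\theta_{\delta,1}$, with $\theta_{\delta,1}$ as in Section 3.2, and $X=a\,x/r$. Since $\rho\nabla\eta=\nabla(\eta-\eta^2/2)$, testing \eqref{mom} with $X$ gives
\[
\frac d{dt}\int aj=\int2a'|\nabla u|^2+\tfrac12\eta^2\dv X-\eta\dv X+\tfrac12\eta\,\Delta\dv X .
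\]
For $r\leq1$ we have $a'\geq\theta_{\delta,1}$ and $n\theta_{\delta,1}\leq\dv X\lesssim1$. In this region $\Delta\dv X$ is supported in $\{r<\delta\}$, where it is $O(\delta^{-2})$. Its contribution is at most
\[
C\delta^{n/2-2}\|\eta(t)\|_{L^2(r<\delta)},
\]
which is bounded and tends to $0$ with $\delta$. We integrate over $(t,t+1)$ and let $\delta\to0$. This yields
\[
\int_t^{t+1}\!\!\int_{r<1}(|\nabla u|^2+\eta^2)\,dx\,ds\lesssim\sup_{s\geq t}\nu(s)\to0 .
\]
Combined with \eqref{free} and \eqref{ext}, this gives
\begin{equation}\label{avg}
\int_t^{t+1}\|\Phi(s)\|_2^2\,ds\to0 .
\end{equation}

\textbf{Step 3. Conclusion.} Write $\Phi=(\Phi_1,\Phi_2)$. As $t\to\infty$, $\Phi\to0$ in $L^2(r>1)$, while $\Lambda e^{-itH}y_+\to0$ in $L^2(r<1)$. So the cross terms in the energy disappear, and
\begin{equation}\label{en}
E(u(t))=E_0(w)+\tfrac12\|\Phi_1(t)\|_2^2+\tfrac14\|\Phi_2(t)\|_2^2+o(1).
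\end{equation}
By \eqref{avg}, $\liminf E(u(t))=E_0(w)$. If $E(u(t))$ has a limit, \eqref{en} then shows that $\|\Phi(t)\|_2\to0$.

Finally we compare $e_\delta$ with $\Phi$, for any $\delta\geq0$. A radial function on $\{r>\delta\}$ can be extended by a constant to the ball. So the Sobolev inequality and \eqref{free} give
\[
\|v\|_{L^{2^*}(r>\delta)}\lesssim\|\Phi\|_{>\delta}+o(1).
\]
By \eqref{W}, the set $\{|v|>3\}$ lies in a fixed ball. Hence \eqref{L4} and \eqref{free} imply
\[
\|v\|_{L^4(r>\delta)}^4\lesssim\|\Phi\|_{>\delta}^2+o(1).
\]
Since $2(v_1-w_1)=-\Phi_2-|v|^2$ and $\Phi$ is bounded in $L^2$, we conclude that
\[
e_\delta(t)\lesssim\|\Phi(t)\|_{>\delta}^{1/2}+o(1).
\]
Now (i), (ii) and (iii) follow from \eqref{ext}, \eqref{avg} and \eqref{en}. If two solutions of \eqref{lin} satisfy (ii), the conserved energy $E_0$ of their difference is zero. So $w$ is unique. This completes the proof of Main Theorem \ref{mt1}.

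\subsection{Nonradial perturbations in dimension four}

We prove Main Theorem \ref{mt2}. Let $n=4$, so that $X_1\subset L^4$. We use two known results.
\begin{itemize}
\item By \cite{KOPV}, \eqref{gp} is globally well-posed in $1+X_1$. The solution is unique in $C(\R;1+X_1)$, conserves $E$, satisfies $\nabla u\in L^2_{loc}(\R;L^4)$, and depends continuously on the data on bounded time intervals.
\item By \cite{GNT06}, solutions of $\partial_ty+iHy=F$ on an interval containing $T$ satisfy
\begin{equation}\label{str}
\|y\|_{L^\infty L^2\cap L^2L^4}\lesssim\|y(T)\|_2+\|F\|_{L^1L^2+L^2L^{4/3}} .
\end{equation}
\end{itemize}
Radial data give radial solutions with constant energy. These scatter by Main Theorem \ref{mt1}(iii) and the time reversal $u\mapsto\bar u(-t)$. It remains to prove openness, and it suffices to treat $t\to+\infty$. Note that \eqref{Q}, \eqref{eqy} and \eqref{N} do not use radial symmetry.

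For $T<T'$ define
\[
S=\|y\|_{L^2(T,T';L^4)}+\|v\|_{L^\infty(T,T';L^4)} .
\]
This is finite and continuous in $T'$. With $y^T(t)=e^{-i(t-T)H}y(T)$, let
\[
S_0(T)=\|v(T)\|_4+\|y^T\|_{L^2(T,\infty;L^4)}+\||\nabla|^{-1}y^T\|_{L^\infty(T,\infty;L^4)} .
\]
We claim that $u$ scatters if $S_0(T)$ is smaller than an absolute constant.

Since $A^{-1}$ and $A^{-1}\dv$ map $L^2$ to $L^4$, \eqref{Q} gives
\[
\|(\nabla v,\eta)\|_4\lesssim\|y\|_4+\|v\|_4\|\nabla v\|_4,\qquad\|v\|_4\lesssim\||\nabla|^{-1}y\|_4+\|v\|_4^2 .
\]
So $\|(\nabla v,\eta)\|_{L^2L^4}\lesssim S$ as long as $S$ is small. By \eqref{N}, $\N$ is the sum of a term bounded by $C|\eta|(|\nabla v|+|\eta|)$ and a term bounded by $C|v|^2(|\nabla v|+|\eta|)$. Therefore
\[
\|\fm\N\|_{L^1L^2+L^2L^{4/3}}\lesssim S^2+S^3 .
\]
We apply \eqref{str} to $y-y^T$ and use $\||\nabla|^{-1}f\|_4\lesssim\|f\|_2$. This gives $S\lesssim S_0(T)+S^2+S^3$. By continuity, $S\lesssim S_0(T)$ for all $T'$. Then \eqref{str} shows that $e^{itH}y(t)$ converges in $L^2$ to some $y_+$. By \eqref{free}, $\||\nabla|^{-1}y(t)\|_4\to0$, and hence $\|v(t)\|_4\to0$. Since $\|A^{-1}|v|^2\|_{H^1}\lesssim\|v\|_4^2$, \eqref{Q} gives
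\[
\|v(t)-Le^{-itH}y_+\|_{X_1}\to0 .
\]
This proves the claim.

Conversely, suppose that $u$ scatters. Then $\|v(t)\|_4\to0$ by \eqref{free}, and $e^{itH}y(t)$ converges in $L^2$ by \eqref{Q}. By \eqref{free} and \eqref{str}, $S_0(T)\to0$ as $T\to\infty$. For fixed $T$, $S_0(T)$ depends continuously on $u(0)\in1+X_1$. So it is small for all nearby initial data, and the corresponding solutions scatter. This completes the proof of Main Theorem \ref{mt2}.

\section{Extensions and future problems}

Lemmas \ref{vir} and \ref{coer} hold in every dimension $n\geq2$. The assumption $n\geq4$ enters in three places: the bound $W\in L^2$, the short range decay $W\lesssim r^{-3/2}$ at infinity, and the boundedness of $r^{n-4}$ at the origin.

The cubic form of the nonlinearity is essential for the cancellation of the terms $a\eta_rG$ in Lemma \ref{vir}. Theorem \ref{liou} cannot hold for general nonlinearities, since the cubic-quintic type equations studied in \cite{LWZ} have radial stationary bubbles.

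For $n\geq5$, we do not know whether a radial weak solution with smooth data becomes smooth after a finite time. We also do not know whether the hypothesis on the energy in Main Theorem \ref{mt1}(iii) is automatically satisfied.

Without symmetry, one expects scattering below the least energy of a traveling wave, as conjectured for $n=3$ in \cite{GNT09}. For $n=4$, it would be interesting to relate the boundary of the open set in Main Theorem \ref{mt2} to the unstable traveling waves and invariant manifolds of \cite{LWZ}.

\section{Appendix}

We show that every radial $u_0=1+v_0\in X_0$ is the initial value of a radial weak solution on $\R$ with $E(u(t))\leq E(u_0)$. This is the standard compactness method \cite{Se}.

Let $\Pi_k$ be the orthogonal projection of $L^2$ onto the functions with Fourier support in $\{1/k\leq|\xi|\leq k\}$. Using smooth radial frequency cutoffs, choose radial $v_{0,k}\in\Pi_kL^2$ with $v_{0,k}\to v_0$ in $X_1\cap L^4$. Then $E(1+v_{0,k})\to E(u_0)$. Since $\Pi_kL^2\subset L^\infty$, the equation
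\[
\partial_tv=i\big(\Delta v+\Pi_k(\eta u)\big),\qquad v(0)=v_{0,k},
\]
is an ordinary differential equation in $\Pi_kL^2$ with a locally Lipschitz vector field. It preserves radial symmetry and conserves $E$. As $\|v\|_2\leq k\|\nabla v\|_2$, its solution $v_k$ is global.

The functions $v_k$ are bounded in $L^\infty(\R;X_1\cap L^4)$. Hence $\eta_ku_k$ is bounded in $L^2+L^{4/3}\subset H^{-n}$, and $\partial_tv_k$ is bounded in $H^{-n}$. As in Lemma \ref{comp}, a subsequence converges in $C_{loc}(\R;L^3_{loc})$, and weakly in $X_1\cap L^4$ at each time. For a test function $\phi$ we have $\Pi_k\phi\to\phi$ in $H^n$. So the limit solves \eqref{gp} with initial value $u_0$. The energy bound follows from weak lower semicontinuity.

\end{document}
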